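\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\define}[1]{\emph{#1}}

\begin{document}

\title{A Tile with Five-fold Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact set with five-fold rotational symmetry which tiles the plane by translations. More generally, for every prime $p\geq 5$ the hexagonal lattice has a compact fundamental domain which is invariant under rotation by $2\pi/p$. The tile is the closure of its interior and its boundary has measure zero. This answers a question of Danzer, Gr\"unbaum, and Shephard for tiles that are not required to be connected. The proof combines integral flows, the absorption method of design theory, and Schmidt's subspace theorem.
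\end{abstract}

\maketitle

\section{Introduction}

In 1982, Danzer, Gr\"unbaum, and Shephard asked whether all the tiles in a tiling of the plane can have five-fold rotational symmetry \cite{DGS}. The question has come to be called the five-fold tiling problem (see \cite{Ka} and \cite[Chapter C]{CFG}). It has several versions, according to how many shapes are allowed and how regular they must be. If we may use infinitely many sizes, then we can cover almost all of the plane with regular pentagons. We consider the opposite extreme, where there is only one shape and it is bounded.

The background to the problem is the crystallographic restriction, which says that a rotation preserving a planar lattice has order $1$, $2$, $3$, $4$, or $6$. This limits the symmetries of a periodic tiling as a whole. However, a symmetry of one tile need not extend to the tiling. By a \define{fundamental domain} for a lattice $L$ we mean a compact set, equal to the closure of its interior, whose translates by $L$ cover the plane and have disjoint interiors. Building on examples of Baake, Klitzing, and Schlottmann and of Elser, Damasco, Frettl\"oh, and Loquias showed that two forbidden orders do occur for fundamental domains with fractal boundary.

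\begin{thm}[\cite{DFL}]\label{DFL_thm}
The square lattice has a fundamental domain with the symmetries of a regular octagon. The hexagonal lattice has a fundamental domain with the symmetries of a regular dodecagon.
\end{thm}

A symmetric fundamental domain for $L$ is also a fundamental domain for each image of $L$ under its symmetries. In Theorem~\ref{DFL_thm} there are just two such images. Grepstad and Kolountzakis \cite{GK} recently proved that any two lattices of equal covolume have a bounded measurable common tile. For more lattices, Kolountzakis \cite{Ko} constructed measurable common tiles which may be unbounded, and bounded ones which may be nonmeasurable, assuming respectively that the dual lattices or the lattices themselves have a direct sum. A rotation of order five produces five lattices, and neither sum is direct, since the fifth roots of unity add to zero.

We show that five-fold symmetry is nevertheless possible, as is every larger prime order.

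\begin{thm}\label{main_thm}
Let $p\geq5$ be prime. The hexagonal lattice has a fundamental domain which is invariant under rotation by $2\pi/p$ and whose boundary has Lebesgue measure zero.
\end{thm}

So a single Jordan measurable shape with five-fold symmetry tiles the plane, and it does so periodically and by translations alone. Our tile is scattered over a large disk. We do not settle the version of the problem in which tiles must be topological disks.

With two lattices, a common tile is a perfect matching in a graph. With $p$ lattices it is a perfect matching in a $p$-uniform hypergraph, and Hall's theorem is not available. We use the absorption method instead. We cover most of the torus with rotated copies of small polygons, push the error into a reserved region, and correct it there using pieces with integer multiplicities of both signs. The negative multiplicities are then cancelled against pieces that were put in place beforehand. The exchanges which do this in Section~\ref{absorber_section} are versions of the octahedra of Graver and Jurkat \cite{GJ}, and we arrange them much as Keevash does in \cite{Ke}; see also the omni-absorbers of Delcourt and Postle \cite{DP}.

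The signed correction comes from flows, as in the constructive circle squaring of Marks and Unger \cite{MU}. In Section~\ref{flow_section} we construct real flows by averaging at dyadic scales. Their convergence rests on a discrepancy estimate in the manner of Laczkovich \cite{L}, which we deduce from the subspace theorem. In Section~\ref{integral_section} we round them to integers. Our flows have order $p-1$, in the sense that their divergence is taken once for each rotated lattice, and we round one order at a time. Here we use the nested finite sets of Gao, Jackson, Krohne, and Seward, following the construction in \cite{MU}. M\'ath\'e, Noel, and Pikhurko \cite{MNP} showed that rounding of this kind can be made Jordan measurable.

There is an apparent circularity in this plan. The pieces placed beforehand must be able to absorb the correction, but the error depends on where they were placed. We break it in Section~\ref{sparse_section} by showing that all sufficiently sparse errors have corrections obeying one common bound. The subspace theorem is the only deep result that we quote.

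\section{Preliminaries}

Fix a prime $p\geq5$. Let $q=p-1$, $\zeta=e^{2\pi i/p}$, and $\omega=e^{2\pi i/3}$. We identify the plane with $\C$, write $x\cdot y$ for the real inner product, and write $D(x,r)$ for a disk. Let
\[L=\Z[\omega],\qquad \T=\C/L,\qquad L_j=\zeta^{-j}L\quad(0\leq j\leq q).\]
The group $\mu_6$ of sixth roots of unity acts on $\T$. The dual lattice $L^*$ is a complex multiple of $L$. Since $\zeta$ has degree $q$ over $\Q(\omega)$, every $\Q(\omega)$-linear relation among $1,\zeta,\ldots,\zeta^q$ has all its coefficients equal.

A \define{Riemann function} is a bounded, compactly supported function which is continuous almost everywhere. We allow values in $\R$ or $\R/\Z$. Unless we say otherwise, functions on $\C$ or on a torus are Riemann functions, and relations between them hold almost everywhere. An $\R/\Z$-valued Riemann function lifts to a real one with the same support which is bounded by $1$: take values in $[t,t+1)$, where $t\in(-1,0)$ has a null level set.

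We think of $x\in\C$ as an edge of a hypergraph on $\T$, whose $j$th \define{vertex} is $\zeta^jx+L$. For a function $a$ on $\C$, define functions on $\T$ by
\[\per a(y)=\sum_{v\in L}a(y+v),\qquad \partial a(y)=\sum_{j=0}^q\sum_{v\in L}a(\zeta^{-j}(y+v)).\]

\begin{lemma}\label{reduction}
If there is an integer-valued Riemann function $a\geq0$ with $\partial a=1$, then Theorem~\ref{main_thm} holds for $p$.
\end{lemma}

\begin{proof}
The function $f(x)=\sum_ja(\zeta^jx)$ is invariant under $\zeta$ and $\per f=1$, so it takes only the values $0$ and $1$. Let $O_i$ be the set of points having a neighborhood on which $f=i$ almost everywhere. Then $O_0$ and $O_1$ are disjoint and open, and their union is conull. So the closure of $O_1$ has null boundary, and its characteristic function is $f$. Its translates by $L$ have disjoint interiors, and their union is closed and conull, hence is the whole plane.
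\end{proof}

Let $\Sigma=\{y\in\T^p:y_0+\dots+y_q=0\}$ and $\Sigma_i=\{y\in\Sigma:y_i=0\}$. Under Haar measure on $\Sigma_i$, any two coordinates other than $y_i$ are independent and uniform.

\begin{lemma}\label{dense}
The tuples $(\zeta^jx)_j$ with $x\in\C$ are dense in $\Sigma$, and those with $x\in L_i$ are dense in $\Sigma_i$.
\end{lemma}

\begin{proof}
A character $(k_j)\in(L^*)^p$ is trivial on the first set of tuples exactly when $\sum_j\zeta^{-j}k_j=0$. Then all $k_j$ are equal, so it is trivial on $\Sigma$. It is trivial on the second set exactly when $\sum_j\zeta^{-j}k_j\in\zeta^{-i}L^*$. Then the $k_j$ with $j\neq i$ are equal, so it is trivial on $\Sigma_i$.
\end{proof}

In particular, for $1\leq j\leq q$ the rank four group $H_j=L+L_j$ is dense in $\C$. Write $[h]$ for the unit point mass at $h$, and let $\Delta_h$ be convolution with $[0]-[h]$. Translating an edge by $L_j$ does not change its $j$th vertex. Hence, if $\tau_j\in L_j$ and $h_j\in\tau_j+L$, then for every $b$,
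\begin{align}
\partial(\Delta_{\tau_0}\Delta_{\tau_1}\cdots\Delta_{\tau_q}b)&=0,\label{box}\\
\partial(\Delta_{\tau_1}\cdots\Delta_{\tau_q}b)&=\per(\Delta_{h_1}\cdots\Delta_{h_q}b).\label{face}
\end{align}

Fix a small $\delta>0$ such that $1/\delta$ is a multiple of $10p$. How small it must be will depend only on $p$. For $1\leq j\leq q$, choose rationally independent $h_{j,1},\ldots,h_{j,4}\in H_j$ such that $h_{j,1}$ and $h_{j,2}$ are within $\delta/10$ of $\delta$ and $i\delta$, and $|h_{j,3}|,|h_{j,4}|\leq\delta$. They generate a subgroup of finite index in $H_j$, which is therefore dense. Let $\Lambda_j$ be the lattice generated by $h_{j,1}$ and $h_{j,2}$. Define
\[\dv_j(v_1,\ldots,v_4)=\sum_{i=1}^4\Delta_{h_{j,i}}v_i,\qquad \cD=\dv_1\dv_2\cdots\dv_q.\]
Here $\cD$ acts on arrays indexed by $\{1,2,3,4\}^q$, which we call \define{flows}, and $\dv_j$ sums over the $j$th index. These operators commute.

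We will need to distinguish two kinds of constants. The letter $C$ denotes constants depending only on $p$. Constants written $C_\delta$ may also depend on $\delta$ and on objects chosen in terms of $\delta$.

\begin{lemma}\label{zero_per}
Suppose $u$ is a Riemann function, a smooth function, or a distribution, which is supported in a disk of radius $K\delta$, and whose translates by $\Lambda_j$ sum to zero. Then $u=\Delta_{h_{j,1}}v_1+\Delta_{h_{j,2}}v_2$, where the $v_i$ are of the same kind and are supported within $C(K)\delta$ of the disk. For real functions, $\|v_i\|_\infty\leq C(K)\|u\|_\infty$.
\end{lemma}

\begin{proof}
Cut $u$ into boundedly many parts using the cells of $\Lambda_j$, or using a smooth partition of unity by $\Lambda_j$-translates. Move every part to one central cell by steps $\pm h_{j,1}$ and $\pm h_{j,2}$. The moved parts sum to zero, and each step contributes a difference of the required form.
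\end{proof}

\section{Constructing real flows}\label{flow_section}

In this section we show that the characteristic function of a suitable polygon differs from a smooth function by $\cD$ of a bounded flow. We need the subspace theorem over $\Q(\omega)$.

\begin{thm}[Schmidt \cite{S}; see {\cite[Section 7.2]{BG}}]\label{subspace}
Let $F_1,\ldots,F_n$ be linearly independent linear forms on $\C^n$ with algebraic coefficients, and let $c>0$. The nonzero $x\in L^n$ with $\prod_i|F_i(x)|<|x|^{-c}$ lie in finitely many proper subspaces of $\Q(\omega)^n$.
\end{thm}

\begin{lemma}\label{diophantine}
If $\xi_1,\ldots,\xi_q\in L$ are nonzero, $D\geq1$, and $|\xi_j-\xi_1|\leq D$ for all $j$, then
\[\prod_{j=1}^q\dist(\zeta^j\xi_j,L)\geq C^{-1}D^{-C}|\xi_1|^{-3/2}.\]
\end{lemma}

\begin{proof}
Let $\eta_j\in L$ be nearest to $\zeta^j\xi_j$, and put $F_j=\zeta^j\xi_j-\eta_j$. This is a nonzero algebraic integer of bounded degree. If $D\geq|\xi_1|^{1/2}$, then its conjugates are at most $CD^2$ in modulus, and the lemma follows by taking norms.

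So assume $D<|\xi_1|^{1/2}$, and let $I\subseteq\{1,\ldots,q\}$ have $q-1$ elements. We claim that $D^q|\xi_1|^{11/10}\prod_{j\in I}|F_j|$ is bounded away from zero. Multiplying over all $I$ then proves the lemma, because $\frac{11}{10}\cdot\frac q{q-1}<\frac32$.

Suppose this quantity tends to zero along a sequence. Then $|\xi_1|\to\infty$. Let $V$ be a minimal $\Q(\omega)$-subspace containing infinitely many of the vectors $x=(\xi_j,\eta_j)_{j\in I}$, and fix $i\in I$. Since $x/\xi_i$ tends to $(1,\zeta^j)_{j\in I}$, every $\Q(\omega)$-linear form vanishing on $V$ vanishes at this point. The numbers $1$ and $\zeta^j$ for $j\in I$ are independent over $\Q(\omega)$, so such a form does not involve the $\eta_j$. Thus $V$ contains all vectors whose $\xi$-coordinates are zero, and the forms $F_j$ for $j\in I$ are independent on $V$. Extend them to a basis of the forms on $V\otimes\C$ using some of the forms $\xi_i$ and $\xi_j-\xi_i$. Along our sequence the product of this basis is $o(|x|^{-1/10})$. Theorem~\ref{subspace}, applied in a basis of the free $\Z[\omega]$-module of integral points of $V$, contradicts the minimality of $V$.
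\end{proof}

For $k\in\Lambda_j^*$ let $t_j(k)=(k\cdot h_{j,3},k\cdot h_{j,4})\in\R^2/\Z^2$, and let $\|t\|$ be the distance from $t$ to $0$ in the sup norm. From now on $r=(r_1,\ldots,r_q)$ ranges over $\{1,2,4,\ldots\}^q$, and $|r|=r_1\cdots r_q$. Let $\cB(r)$ be the set of $k\in\prod_j\Lambda_j^*$ with $\|t_j(k_j)\|\leq1/r_j$ for all $j$. Let $\cB^*(r)$ be the set of those in which every $k_j$ is nonzero. Put $D(k)=1+\max_j|k_j-k_1|$.

\begin{cor}\label{count}
For $D,M\geq1$, the number of $k\in\cB^*(r)$ with $D(k)\leq D$ and $|k_1|\leq M$ is at most $C_\delta D^CM^2|r|^{-4/3}$. Also, $\|t_j(k)\|\geq C_\delta^{-1}|k|^{-3/2}$ for all nonzero $k\in\Lambda_j^*$.
\end{cor}

\begin{proof}
Choose $N$ such that $NH_j$ lies in the group generated by the $h_{j,i}$, for every $j$. Suppose all $k_j$ are nonzero, $\|t_j(k_j)\|\leq2/r_j$, and $D(k)\leq2D$. Then $Nk_j$ is within $C_\delta/r_j$ of both $L^*$ and $\zeta^{-j}L^*$. So there is $\xi_j\in L^*$ within $C_\delta$ of $Nk_j$ with $\dist(\zeta^j\xi_j,L^*)\leq C_\delta/r_j$. We may take $\xi_j\neq0$, since if the nearest point is $0$, then $r_j\leq C_\delta$. Lemma~\ref{diophantine} gives
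\[|k_1|\geq M_0,\quad\text{where }M_0=C_\delta^{-1}D^{-C}|r|^{2/3}.\]
The second assertion follows by taking all but one of the $r_j$ equal to $1$.

For the first, there is nothing to count unless $M\geq M_0$. If $k$ and $k'$ are both counted and $|k_1-k_1'|>2D$, then the above applies to $k-k'$, so $|k_1-k'_1|\geq M_0$. Hence a disk of diameter $M_0/2$ contains the first entries of at most $C_\delta D^{2q}$ counted tuples. Cover $D(0,M)$ by $C(M/M_0)^2$ such disks.
\end{proof}

A \define{$\theta$-polygon} is a convex polygon of diameter at most $1$ whose sides are parallel to vectors in $\Theta=\{e^{i(\theta+\pi n/2p)}:n\in\Z\}$. Note that $\Theta$ is invariant under multiplication by $\zeta$ and by $i$.

\begin{lemma}\label{flow_lemma}
There are an angle $\theta$, a smooth function $\vartheta$, and arrays $\kappa_r$ of atomic measures of total variation at most $C_\delta|r|$, with $\vartheta$ and $\kappa_r$ supported in $D(0,C\delta)$, such that $\sum_r\cD\kappa_r=[0]-\vartheta$ as distributions, and
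\[\|\kappa_r*1_P\|_\infty\leq C_\delta|r|^{-1/4}\]
for every $\theta$-polygon $P$.
\end{lemma}

\begin{proof}
For summable $w\colon\Z^2\to\R$ and smooth compactly supported $\varphi$, let
\[\sigma_j(w,\varphi)=\sum_{n\in\Z^2}\ \sum_{x\in n_1h_{j,3}+n_2h_{j,4}+\Lambda_j}w(n)\varphi(x)[x].\]
If $c_j$ is the covolume of $\Lambda_j$, then by Poisson summation this measure has Fourier transform
\begin{equation}\label{poisson}
c_j^{-1}\sum_{k\in\Lambda_j^*}\hat w(t_j(k))\,\hat\varphi(\xi-k).
\end{equation}

Choose a smooth $\psi_j\geq0$ supported in $D(0,3\delta)$ whose $\Lambda_j$-translates sum to $1$, with $\psi_j(0)=1$. Choose an even smooth $\chi$ supported in $(-1,1)^2$ which is $1$ on $[-\frac12,\frac12]^2$. For $s=1,2,4,\ldots$, define $w_s$ by $\hat w_s(t)=\chi(st)$ for $t\in[-\frac12,\frac12]^2$. The measures $\sigma_j(w_s,\psi_j)$ have bounded total variation. The first of them is $[0]$, and by \eqref{poisson} they converge weakly to $\psi_j/c_j$.

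The function $\hat w_s-\hat w_{2s}$ is supported where $1/(4s)\leq\|t\|\leq1/s$. Define $u_{s,1}$ and $u_{s,2}$ by
\[\hat u_{s,l}(t)=\frac{(\hat w_s(t)-\hat w_{2s}(t))(1-e^{2\pi it_l})}{|1-e^{2\pi it_1}|^2+|1-e^{2\pi it_2}|^2}.\]
Then $w_s-w_{2s}=\Delta_{(1,0)}u_{s,1}+\Delta_{(0,1)}u_{s,2}$. Derivatives of $\hat u_{s,l}$ of order $n$ are $O(s^{n+1})$, so $|u_{s,l}(n)|\leq Cs^{-1}(1+|n|/s)^{-4}$. If $\psi'=[-h_{j,3}]*\psi_j$, then
\[\sigma_j(\Delta_{(1,0)}u,\psi_j)=\Delta_{h_{j,3}}\sigma_j(u,\psi')+\sigma_j(u,\psi_j-\psi').\]
Lemma~\ref{zero_per} applies to $\psi_j-\psi'$, and $\sigma_j(u,\Delta_h\varphi)=\Delta_h\sigma_j(u,\varphi)$ for $h\in\Lambda_j$. Treating $\Delta_{(0,1)}$ in the same way, we obtain
\[\sigma_j(w_s,\psi_j)-\sigma_j(w_{2s},\psi_j)=\dv_j\kappa_{j,s},\]
where each entry of $\kappa_{j,s}$ is a sum of at most two measures $\sigma_j(u_{s,l},\varphi)$, with $\varphi$ from a fixed finite set. Let $\kappa_r=\kappa_{1,r_1}*\dots*\kappa_{q,r_q}$. The sum of $\cD\kappa_r$ telescopes to the convolution of the measures $[0]-\psi_j/c_j$, which has the form $[0]-\vartheta$.

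Next we choose $\theta$. Let $\Phi_\theta(\xi)=\sum_{e\in\Theta}(1+|\xi|)^{-1}(1+|\xi\cdot e|)^{-1}$. By the divergence theorem, $|\hat1_P|\leq C\Phi_\theta$ for convex polygons $P$ of bounded diameter with sides parallel to vectors in $\Theta$. For a large constant $A$, put
\[S_\theta(r)=\sum_{k\in\cB^*(r)}\int\frac{\Phi_\theta(\xi)}{1+|\xi|/|r|^2}\prod_j(1+|\xi-k_j|)^{-A}\,d\xi.\]
The average over $\theta$ of the fraction is at most $CG(\xi)$, where
\[G(\xi)=\frac{\log(2+|\xi|)}{(1+|\xi|)^2(1+|\xi|/|r|^2)}.\]
We have $G(\xi)\leq CG(k_1)(1+|\xi-k_1|)^4$ and $\prod_j(1+|\xi-k_j|)\geq D(k)$. So the average of $S_\theta(r)$ is at most $C\sum_kD(k)^{7-A}G(k_1)$. Splitting $D(k)$ and $|k_1|$ into dyadic ranges, Corollary~\ref{count} bounds this by $C_\delta|r|^{-4/3}\log^2(2|r|)$. Thus $\sum_r|r|^{5/4}S_\theta(r)$ has finite average, and we can fix $\theta$ with $S_\theta(r)\leq C_\delta|r|^{-5/4}$ for all $r$.

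Let $\rho$ be a standard mollifier of radius $|r|^{-2}$. Since $\hat u_{s,l}(0)=0$, Fourier inversion and \eqref{poisson} give
\[\|\kappa_r*\rho*1_P\|_\infty\leq C_\delta|r|S_\theta(r).\]
The remainder $|1_P-\rho*1_P|$ is at most a sum of functions $\rho*1_R$, where $R$ is a rectangle of area at most $C|r|^{-2}$ around a side of $P$. To estimate it we need a positive kernel. Convolving $(1+|x|)^{-4}$ with a nonnegative Schwartz function of small spectrum gives $V\geq C^{-1}(1+|x|)^{-4}$ with $\hat V$ bounded and supported in $(-1,1)^2$. Let $v_s(n)=s^{-2}V(n/s)$. Then $|u_{s,l}|\leq Csv_s$, and $\hat v_s$ is bounded and supported where $\|t\|\leq1/s$. So for a fixed smooth $\varphi\geq0$, we have $|\kappa_r|\leq C_\delta|r|\kappa_r^+$, where $\kappa_r^+$ is the convolution of the measures $\sigma_j(v_{r_j},\varphi)$. Apply \eqref{poisson} again. The tuples in $\cB(r)$ with a zero entry contribute at most $C_\delta$ times the area of $R$, so
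\[\|\kappa_r^+*\rho*1_R\|_\infty\leq C_\delta(S_\theta(r)+|r|^{-2}).\]
Together these estimates prove the lemma.
\end{proof}

We fix $\theta$, $\vartheta$, and $\kappa_r$ for the rest of the paper. For smooth functions we only need finitely many moments to vanish.

\begin{lemma}\label{smooth_lemma}
Let $\Omega$ be a rectangle. Suppose $\varphi$ is smooth, supported in $\Omega$, and orthogonal to all polynomials of degree less than $q$. Then $\varphi=\cD\beta$, where $\beta$ is smooth and supported within $C\delta$ of $\Omega$. Moreover, $\|\beta\|_\infty\to0$ as $\varphi\to0$ in $C^\infty$.
\end{lemma}

\begin{proof}
For functions on an interval, fix a bump function $\psi$ of integral $1$, and let $Jf$ be the compactly supported primitive of $f-\psi\int f$. Iterating gives $f=(J^qf)^{(q)}+\sum_{n<q}m_n(f)\psi^{(n)}$, where $m_n$ is integration against a polynomial of degree $n$. Applying this along both sides of $\Omega$ writes $\varphi$ as a sum of derivatives of order $q$ of smooth functions supported in $\Omega$, which depend continuously on $\varphi$.

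It now suffices to write each first derivative $u$ of $[0]$ as $\dv_j$ of distributions supported in $D(0,C\delta)$. The $\Lambda_j$-periodization of $u$ has mean zero. By Fourier series and the last part of Corollary~\ref{count}, it equals $\Delta_{h_{j,3}}u_3+\Delta_{h_{j,4}}u_4$ for periodic distributions $u_3$ and $u_4$. Apply Lemma~\ref{zero_per} to $u-\Delta_{h_{j,3}}(\psi_ju_3)-\Delta_{h_{j,4}}(\psi_ju_4)$.
\end{proof}

\section{Integral flows}\label{integral_section}

Our next goal is to round flows, with constants that do not depend on $\delta$.

\begin{lemma}\label{rounding}
If $\beta$ is a real flow and $\cD\beta$ is integer-valued, then there is an integer-valued flow $b$ with $\cD b=\cD\beta$ and $|b-\beta|\leq C$, which is supported within $C\delta$ of the support of $\beta$.
\end{lemma}

We will solve equations modulo $1$, where all functions are bounded, and then lift the solutions. We begin on a torus, using the following lemma, which is proved in Appendix~\ref{toast_appendix}. Distances within an orbit of $\Z^d$ are measured in the sup norm, and $R_n=100^{n+1}$.

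\begin{lemma}\label{toast}
Suppose $\Z^d$ acts freely and ergodically by translations on a torus. There are Jordan measurable sets $V_n$ for $n\geq1$, and for each $v\in V_n$ a set $S_n(v)$ in the $R_n/4$-ball around $v$, called a \define{piece of level $n$}, such that:
\begin{enumerate}
\item The set $\{g\in\Z^d:g\cdot v\in S_n(v)\}$ is locally constant at almost every $v\in V_n$.
\item Two distinct pieces are more than $100$ apart, unless one has higher level and contains the $100$-neighborhood of the other.
\item In almost every orbit, every finite set is contained in a piece.
\end{enumerate}
\end{lemma}

Suppose that translations $s_1,\ldots,s_4$ generate a free action of $\Z^4$ on a torus, and that $s_1$ and $s_2$ generate a dense subgroup. Write $\Delta_i$ for $\Delta_{s_i}$. A \define{cycle} is a pair $z=(z_1,z_2)$ with $\Delta_1z_1+\Delta_2z_2=0$. Part (3) below is a form of the rounding lemma of Marks and Unger \cite{MU}.

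\begin{lemma}\label{torus_lemma}
For $\R/\Z$-valued Riemann functions on this torus:
\begin{enumerate}
\item Every function has the form $\Delta_1v_1+\Delta_2v_2$.
\item Every cycle has the form $\Delta_3w+\Delta_4w'$, where $w$ and $w'$ are cycles.
\item Every cycle lifts to a real cycle bounded by $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\curl g=(\Delta_2g,-\Delta_1g)$. On a box in an orbit, partial sums write any function as $\Delta_i$ of another, and any cycle as a curl. Give the piece $S_n(v)$ the box of radius $R_n/2$ around $v$. It contains the boxes of all pieces inside $S_n(v)$. We use the action of $\Z^2$ for (1) and (3), and that of $\Z^4$ for (2).

The equations in (1) and (2) can be solved on any box. For (2), write the cycle as $\curl\Delta_3g$, and take $w=\curl g$ and $w'=0$. Away from the boundary of the box, two solutions of (1) differ by $\curl f$ for some $f$. Two solutions of (2) differ by $(\curl g,\curl g')$, where $\Delta_3g+\Delta_4g'$ does not depend on the first two coordinates. Subtracting from $g$ a function of the last two coordinates, we may assume $\Delta_3g+\Delta_4g'=0$. So the difference has the form $(\curl\Delta_4f,-\curl\Delta_3f)$. In both cases, adding such an expression with an arbitrary $f$ preserves the equation.

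By induction on level, we give each piece $S$ a solution on its box. Start with the solution obtained from partial sums. For each maximal piece $S'$ properly inside $S$, express the difference from the solution of $S'$ by a function $f$ as above, set $f$ to zero outside the $10$-neighborhood of $S'$, and make the resulting correction. These corrections have disjoint supports, and afterwards the two solutions agree on $S'$. The solutions therefore stabilize to a solution on almost every orbit. Near almost every point it is a fixed integer combination of translates of the given functions, so it is a Riemann function. This proves (1) and (2).

For (3), let $g_S$ be the potential modulo $1$ for the cycle which partial sums give on the box of $S$. If $S'$ is inside $S$, then $g_{S'}-g_S$ is a constant $c_{S,S'}$ near $S'$. Lift all the $g_S$ and $c_{S,S'}$ to one interval $[t,t+1)\subseteq(-1,1)$. Only countably many functions on the torus are involved, so we can choose $t$ to preserve continuity almost everywhere. Inductively, let $G_S$ equal $G_{S'}-c_{S,S'}$ on each maximal piece $S'$ properly inside $S$, and $g_S$ elsewhere. Then $G_S\equiv g_S$ modulo $1$. At points of $S'$ adjacent to its complement, $G_{S'}=g_{S'}$ by Lemma~\ref{toast}(2). So by induction, adjacent values of $G_S$ differ by at most $2$. The differences inside $S'$ are those of $G_{S'}$, so $\curl G_S$ stabilizes to the required cycle.
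\end{proof}

We now return to the plane. A \define{$j$-cycle} is a quadruple $z$ with $\dv_jz=0$.

\begin{lemma}\label{plane_lemma}
Let $1\leq j\leq q$.
\begin{enumerate}
\item Every $\R/\Z$-valued function $u$ on $\C$ has the form $\dv_jv$.
\item Every $\R/\Z$-valued $j$-cycle $z$ is congruent modulo $1$ to $\dv_{j+1}\cdots\dv_qw$, where $w$ is an array of real $j$-cycles bounded by $C$.
\end{enumerate}
Here $v$ and $w$ are supported within $C\delta$ of the supports of $u$ and $z$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{torus_lemma} on $\C/\Lambda_j$ with $s_1=h_{j,3}$ and $s_2=h_{j,4}$. If $j'\neq j$, then $H_j+H_{j'}$ has rank six, so two of the $h_{j',i}$ can serve as $s_3$ and $s_4$.

For (1), cut $u$ along a grid of $\delta$-squares and treat each part separately. Solve the periodized equation by Lemma~\ref{torus_lemma}(1), and restrict the solution to one nearby cell of $\Lambda_j$. This gives $v_3$ and $v_4$, and Lemma~\ref{zero_per} gives $v_1$ and $v_2$.

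For (2), we first reduce to small supports. For grid squares $Q$ and $Q'$ let
\[f_{Q,Q'}=1_{Q'}\dv_j(1_Qz)-1_Q\dv_j(1_{Q'}z).\]
This is antisymmetric, it vanishes unless the squares are within $C\delta$ of each other, and its sum over $Q'$ is $\dv_j(1_Qz)$. By (1), $f_{Q,Q'}=\dv_je_{Q,Q'}$, where we choose $e_{Q',Q}=-e_{Q,Q'}$ and $e_{Q,Q}=0$. Then $z$ is the sum of the $j$-cycles $1_Qz-\sum_{Q'}e_{Q,Q'}$, whose supports lie within $C\delta$ of $Q$. So we may assume $z$ is supported in a disk of radius $C\delta$.

The periodization of $(z_3,z_4)$ is a cycle on $\C/\Lambda_j$. Applying Lemma~\ref{torus_lemma}(2) repeatedly and then (3), it is congruent to $\dv_{j+1}\cdots\dv_q$ of an array of real cycles bounded by $2$. Restrict these to one nearby cell and complete them to real $j$-cycles $w'$ by Lemma~\ref{zero_per}. Then $z'=z-\dv_{j+1}\cdots\dv_qw'$ is a $j$-cycle modulo $1$ whose last two entries have zero periodization.

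For an antisymmetric matrix $\gamma$ of functions with zero diagonal, let $d\gamma$ be the $j$-cycle $(d\gamma)_i=\sum_l\Delta_{h_{j,l}}\gamma_{il}$. We claim that $z'=d\gamma$ for some $\gamma$ supported in a disk of radius $C\delta$. By Lemma~\ref{zero_per}, we can subtract such a cycle to make $z'_3=z'_4=0$. What remains is a finitely supported cycle on each coset of $\Lambda_j$, and partial sums write it as the curl of a function supported in the same box. This proves the claim. By (1), $\gamma=\dv_{j+1}\cdots\dv_q\gamma'$. Lift $\gamma'$ to an antisymmetric real array and let $w=w'+d\gamma'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rounding}]
Suppose $\dv_j\cdots\dv_q\beta$ is integer-valued, as it is for $j=1$. For each value of the first $j-1$ indices, $\dv_{j+1}\cdots\dv_q\beta$ is a $j$-cycle modulo $1$. Let $w$ be given by Lemma~\ref{plane_lemma}(2), and replace $\beta$ by $\beta-w$. This does not change $\cD\beta$, since $\dv_jw=0$, and it makes $\dv_{j+1}\cdots\dv_q\beta$ integer-valued. After $q$ steps, $\beta$ itself is integer-valued.
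\end{proof}

\section{Signed covers of sparse sets}\label{sparse_section}

Let $I_1=[1/10,9/10]$, $I_2=\omega I_1$, and $I=I_1\cup I_2$. We will push the error in our construction into a neighborhood of $I$. Fix $C_0$, depending only on $p$, such that $\vartheta$ is supported in $D(0,(C_0-5p)\delta)$. Let $\Omega_i$ be the smallest open rectangle parallel to $I_i$ containing its open $C_0\delta$-neighborhood. Since $\delta$ is small, these rectangles are disjoint and $\Omega=\Omega_1\cup\Omega_2$ injects into $\T$. The \define{moments} of a function or measure on $\Omega$ are its integrals over $\Omega_1$ and over $\Omega_2$ against the monomials of degree less than $q$.

\begin{lemma}\label{moments}
There are at most $C$ smooth functions $g_s$, each supported in a disk of radius $\delta$, and vectors $v_{s,j}\in L$, such that the functions
\[\Psi_sg_s,\quad\text{where }\Psi_sg(y)=\sum_{j=0}^qg(\zeta^{-j}(y+v_{s,j})),\]
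are supported in $\Omega$, and their linear combinations have all possible moments.
\end{lemma}

Note that $\per\Psi_sg=\partial g$ for every $g$.

\begin{proof}
It suffices to show that the edges with all vertices in $\Omega$ span the space of moments, since we can then take narrow bump functions at finitely many of them. Suppose $f$ is a polynomial on each $\Omega_i$, and its sum over the vertices of any such edge is zero. By Lemma~\ref{dense}, $\sum_jf(y_j)=0$ whenever $y_0,\ldots,y_q\in\Omega$ have their sum in $L$. Such tuples meeting both rectangles exist, because $\frac12+\frac12=\frac13+\frac13+\frac13=1$. Moving two points in opposite directions shows that $\nabla f$ is the same at all points of the tuple. Any two points can be moved independently, with a third compensating. So $f(y)=\xi\cdot y+c_i$ on $\Omega_i$, for a common $\xi$.

Take three points in $I_1$ and $p-3$ in $I_2$. The three points may all be $1/3$ or all be $2/3$, so $\xi\cdot1=0$. Symmetrically, $\xi\cdot\omega=0$. Finally $3c_1+(p-3)c_2=(p-3)c_1+3c_2=0$, so $f=0$.
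\end{proof}

We now introduce a second parameter $\epsilon>0$, which will be small in terms of $\delta$. No constant $C$ or $C_\delta$ depends on it. Let $B=\lfloor\epsilon^{-1/p}\rfloor$ and $m=4000p$. For each $1\leq j\leq q$, choose $t_{j,0},\ldots,t_{j,2m}\in H_j$ within $\delta B^{-m-2}$ of the respective points
\[\delta B^{-j},\qquad \delta B^{-1}e^{i\theta},\ldots,\delta B^{-m}e^{i\theta},\qquad \delta B^{-1}ie^{i\theta},\ldots,\delta B^{-m}ie^{i\theta}.\]
Let $E=\{\sum_jk_jt_{j,0}:k_j\in\Z,\ |k_j|<B\}$. Such a sum has modulus at least $\delta B^{-q}/2$ unless every $k_j$ is zero. Call a subset $U$ of the $\delta$-neighborhood of $I$ \define{sparse} if it has area at most $2p\epsilon$, it is a union of at most $\epsilon^{-500}$ nonoverlapping $\theta$-polygons, and no two of its points differ by a nonzero element of $E$.

\begin{lemma}\label{sparse_lemma}
For all sufficiently small $\epsilon$ there is a function $W$, which is a sum of at most $C$ characteristic functions of translates of the $C\delta$-neighborhood of $I$, with the following property. For every sparse $U$ there is an integer-valued $b$ with $|b|\leq W$ and $\partial b=\per1_U$.
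\end{lemma}

The point is that $W$ has integral at most $C\delta$ and does not depend on $U$. Roughly, the vectors $t_{j,i}$ spread $U$ out using flows bounded by $1$. The result is so small that the constants $C_\delta$ of Section~\ref{flow_section} do no harm.

\begin{proof}
Let $\nu_{j,i}$ be the uniform probability measure on $\{kt_{j,i}:0\leq k<B\}$. Let $\gamma_j=\nu_{j,1}*\dots*\nu_{j,2m}$ and $\nu_j=\nu_{j,0}*\gamma_j$. These are supported in $D(0,4\delta)$. Write
\begin{equation}\label{split}
1_U=([0]-\nu_1)*\dots*([0]-\nu_q)*1_U+Y.
\end{equation}

We have $[0]-\nu_j=\sum_i([0]-\nu_{j,i})*\nu_{j,0}*\dots*\nu_{j,i-1}$, and $[0]-\nu_{j,i}$ is $\Delta_{t_{j,i}}$ of a positive measure which is at most $B\nu_{j,i}$. So $[0]-\nu_j=\sum_i\Delta_{t_{j,i}}\alpha_{j,i}$, where each $\alpha_{j,i}\geq0$ is at most the convolution of $B\nu_{j,0}$ with a probability measure. Since $U$ is sparse, $B\nu_{1,0}*\dots*B\nu_{q,0}*1_U\leq1$. Hence the first term in \eqref{split} equals
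\[\sum_{\mathbf i}\Delta_{\mathbf i}\beta_{\mathbf i},\qquad \Delta_{\mathbf i}=\Delta_{t_{1,i_1}}\cdots\Delta_{t_{q,i_q}},\qquad0\leq\beta_{\mathbf i}\leq1,\]
where $\mathbf i$ ranges over $\{0,\ldots,2m\}^q$.

We claim that $\sum_r\|\kappa_r*Y\|_\infty\to0$ as $\epsilon\to0$, uniformly in $U$. The function $Y$ is a signed sum of fewer than $2^q$ terms, each the convolution of some $\gamma_j*1_U$ with a probability measure. So it suffices to consider $\gamma_j*1_U$. Let $\gamma$ be the uniform probability density on the square with sides $\delta e^{i\theta}$ and $\delta ie^{i\theta}$. Lemma~\ref{flow_lemma} applied to this square gives
\[\|\kappa_r*\gamma*1_U\|_\infty\leq C_\delta\epsilon|r|^{-1/4}.\]
The atoms of $\gamma_j$ lie within $\delta B^{-m}$ of the corresponding points of a grid of mesh $\delta B^{-m}$ in the square. So $\|(\gamma_j-\gamma)*1_P\|_\infty\leq CB^{-m}$ for each convex polygon $P$. Using either the total variation of $\kappa_r$ or the estimate for $\kappa_r*1_P$, we get
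\[\|\kappa_r*(\gamma_j-\gamma)*1_U\|_\infty\leq C_\delta\epsilon^{-500}\min(|r|B^{-m},|r|^{-1/4})\leq C_\delta\epsilon^{-500}B^{-m/6}|r|^{-1/24}.\]
The claim follows by our choice of $m$.

Now $Y=\cD(\sum_r\kappa_r*Y)+\vartheta*Y$, and the series is a Riemann function since it converges uniformly. The function $\vartheta*Y$ is supported in $\Omega$, and it tends to zero in $C^\infty$ since $\|Y\|_1\leq C\epsilon$. By Lemma~\ref{moments} it has the same moments as some $\sum_sc_s\Psi_sg_s$ with $c_s\to0$. Apply Lemma~\ref{smooth_lemma} to the difference on each $\Omega_i$. For small $\epsilon$ we obtain
\begin{equation}\label{real_solution}
1_U=\sum_{\mathbf i}\Delta_{\mathbf i}\beta_{\mathbf i}+\sum_s\Psi_s(c_sg_s)+\cD\beta,
\end{equation}
where $\beta_{\mathbf i}$, $c_sg_s$, and $\beta$ are bounded by $1$, and $\beta_{\mathbf i}$ and $\beta$ are supported within $C\delta$ of $I$.

It remains to round. By repeated use of Lemma~\ref{plane_lemma}(1), $\beta_{\mathbf i}$ is an integer-valued function $b_{\mathbf i}$ plus $\cD$ of a flow bounded by $1$. Let $\cD^{(j)}$ be defined like $\cD$, with all vectors multiplied by $\zeta^{-j}$. The same lemma and its rotations show that $c_sg_s$ is an integer-valued function $g_s'$ plus $\cD^{(0)}\cdots\cD^{(q)}$ of an array bounded by $1$. Because of the factor $\cD^{(j)}$, the $j$th summand of $\Psi_s(c_sg_s-g'_s)$ is $\cD$ of a flow bounded by $C$. Moving these errors to the last term of \eqref{real_solution}, we have
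\[1_U=\sum_{\mathbf i}\Delta_{\mathbf i}b_{\mathbf i}+\sum_s\Psi_sg'_s+\cD\beta'.\]
Here $\cD\beta'$ is integer-valued, so by Lemma~\ref{rounding} we may assume that $\beta'$ is too. All these functions are bounded by $C$, and their supports have grown by at most $C\delta$.

Apply $\per$ to both sides. By \eqref{face}, the right side becomes $\partial b$, where $b$ is $\sum_sg'_s$ plus at most $C$ signed translates of the $b_{\mathbf i}$ and the entries of $\beta'$. The translations depend only on the $t_{j,i}$ and $h_{j,i}$. This gives $W$.
\end{proof}

\section{Removing negative multiplicities}\label{absorber_section}

Next we move the negative part of a signed cover into a fixed family of edges whose vertices are far apart.

\begin{lemma}\label{absorber}
For every $K$ there is $C(K)$, depending only on $K$ and $p$, such that the following holds. Let $x_1,\ldots,x_n\in\C$, and suppose that for each $y\in\T$ there are at most $K$ pairs $(i,j)$ with $\zeta^jx_i$ within $2\delta$ of $y$. Let $Z\subseteq\T$ have at most $n$ points, and suppose $C(K)n\delta^2<1$. Then there is a set $F\subseteq\C$ of at most $C(K)n$ points such that:
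\begin{enumerate}
\item The points $u\zeta^jx\in\T$, for $u\in\mu_6$, $0\leq j\leq q$, and $x\in F$, are more than $4\delta$ from each other and from $Z$.
\item If $a$ is integer-valued, $|a|\leq\sum_i1_{D(x_i,\delta)}$, and $\partial a\geq0$, then there is an integer-valued $a'$ with $\partial a'=\partial a$ and $a'\geq-\sum_{x\in F}1_{D(x,\delta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=\sum_i(1_{P_i}-1_{N_i})$ with Jordan measurable $P_i,N_i\subseteq D(x_i,\delta)$. We call the points of $P_i$ and $N_i$ positive and negative edges with label $i$. For $\tau=(\tau_0,\ldots,\tau_q)$ with $\tau_j\in L_j$, let $\tau_S=\sum_{j\in S}\tau_j$. By \eqref{box}, adding $\sum_S(-1)^{|S|}[x+\tau_S]$ does not change the signed count at any vertex. To \define{split} a positive edge $x$ along $\tau$ is to replace it by $\sum_{S\neq\emptyset}(-1)^{|S|+1}[x+\tau_S]$. We first describe $a'$ in terms of certain free vectors, and choose them afterwards.

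Split every positive edge with label $i$ along a tuple $\tau^i$ of free vectors. Among the edges replacing $x$ is the positive edge $x+\tau^i_j$, which shares the $j$th vertex of $x$. Call it a \define{port} at that vertex. Since $\partial a\geq0$, at each point of $\T$ there are at least as many ports as incidences with the original negative edges. Assign distinct ports to these incidences, in lexicographic order of $(i,j)$.

Let $x$ be an original negative edge. Rotating an edge by $\zeta$ only permutes its vertices, so we may replace the port assigned to the $j$th vertex of $x$ by a rotated copy of the form $x+\sigma_j$, where $\sigma_j\in L_j$. The \define{type} of $x$ is its label together with the pairs $(i',j')$ of its ports. There are at most $nK^p$ possible types. The type determines $\sigma_j$ to within $2\delta$, and hence exactly.

Each type has its own free vectors $\sigma'_j\in L_j$ and $\upsilon^j_l\in L_l$ for $l\neq j$. Put $\upsilon^j_j=\sigma'_j-\sigma_j$. Split $x+\sigma_j$ along $\upsilon^j$, which produces the positive edge $x+\sigma'_j$. Then make the replacement
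\[\sum_j[x+\sigma_j']-[x]\quad\longmapsto\quad\sum_{|S|\geq2}(-1)^{|S|}[x+\sigma'_S].\]
Let $a'$ be the result. It is a Riemann function, since we have made finitely many kinds of replacement, each on a Jordan measurable set. The original negative edges are gone. The new ones lie, with multiplicity at most one, in disks of radius $\delta$ around the points
\[x_i+\tau^i_S,\qquad x_i+\sigma_j+\upsilon^j_S\quad(|S|\geq2\text{ even}),\qquad x_i+\sigma'_S\quad(|S|\geq3\text{ odd}),\]
taken over all labels and types. Let $F$ consist of these points. It does not depend on $a$, and it satisfies (2).

To obtain (1), we choose the free vectors for one label at a time, and then for one type at a time. The vertices $(\zeta^l\tau)_l$ of a free vector $\tau\in L_j$ form a point of $\Sigma_j$. The conditions in (1) are open, so by Lemma~\ref{dense} it suffices to show that they hold with positive probability when these points are chosen independently from Haar measure.

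Each point $x$ added to $F$ at the current step is a constant plus a sum of at least two free vectors, which lie in different lattices $L_j$. Its $l$th vertex depends on the nonempty set $A(x,l)$ of those which are not in $L_l$, and so it is uniformly distributed. For fixed $l$, the set $A(x,l)$ determines $x$. Indeed, it determines which tuple $\tau^i$, $\upsilon^j$, or $\sigma'$ is being summed, since only the last case involves two of the $\sigma'_j$. It also determines $S\setminus\{l\}$, and parity then determines $S$.

We claim that $u\zeta^lx-u'\zeta^{l'}x'$ is uniformly distributed whenever $(u,l,x)\neq(u',l',x')$ arise at the same step. This is clear if $A(x,l)\neq A(x',l')$. Otherwise $(u,l)\neq(u',l')$, and a common free vector contributes $uy_l-u'y_{l'}$, where $y$ is uniform in some $\Sigma_j$ with $j\neq l,l'$. This is uniform if $l\neq l'$ by independence, and if $l=l'$ because $u-u'$ maps $\T$ onto itself. So the current step fails with probability at most $C(K)n\delta^2<1$.
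\end{proof}

\section{Proof of Theorem~\ref{main_thm}}

Call $p$ disks in $\T$ \define{balanced} if they have the same radius and their centers sum to zero. By Lemma~\ref{dense}, balanced disks are as close as we like to the $p$ rotated images of one disk in $\C$. We use the hexagonal lattice because it supplies many balanced tuples. A free $\mu_6$-orbit in $\T$ splits into three pairs with sum zero, and also into two triples with sum zero. Given $p$ free orbits of disks of one radius, split three of the orbits into triples and the others into pairs. These combine into six balanced tuples, each made of one triple and $(p-3)/2$ pairs.

\begin{lemma}\label{packing}
Fix $n$, and let $\epsilon$ be sufficiently small. Any $\mu_6$-invariant family of at most $n$ disjoint closed disks in $\T$ can be extended by balanced tuples to a family of at most $\epsilon^{-70}$ disjoint disks which covers all but area $\epsilon$ of $\T$. The new radii are at least $\epsilon^{35}$.
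\end{lemma}

\begin{proof}
Let $\rho_i=100^{-i}\rho_0$, where $\rho_0$ is small in terms of $n$. At stage $i\geq0$, let $v_i$ be the uncovered area. Let $G$ be the set of points more than $2\rho_i$ from all earlier disks and from the finitely many points with nontrivial stabilizer in $\mu_6$. The six images of a point of $G$ are more than $2\rho_i$ apart. Choose a maximal $\mu_6$-invariant subset of $G$ whose points are more than $2\rho_i$ apart. The disks of radius $\rho_i$ around these points have at least a quarter of the area of $G$. Discard fewer than $p$ orbits so that the number of orbits is divisible by $p$, and add the rest.

We show by induction that $v_i\leq(7/8)^i$. The uncovered area outside $G$ is at most
\[Cn\rho_i+\sum_{l<i}8(\rho_i/\rho_l)v_l\leq\tfrac15(7/8)^i.\]
So $v_{i+1}\leq\frac34v_i+\frac1{20}(7/8)^i+6p\pi\rho_i^2\leq(7/8)^{i+1}$. Stop when $(7/8)^i\leq\epsilon$. The bounds follow since $\log100/\log(8/7)<35$.
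\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Let $\epsilon$ be small, and put $\eta=\epsilon^{72}$. Consider the grid of $\eta$-squares in $\C$ with sides parallel to $e^{i\theta}$ and $ie^{i\theta}$. Let $P_\rho$ be the union of the squares contained in $D(0,\rho-\eta)$. To \define{fill} a balanced tuple of disks of radius $\rho$, we choose $x\in\C$ whose vertices are within $\eta$ of the centers, and take the function $1_{x+P_\rho}$. Each set $\zeta^j(x+P_\rho)$ projects into the corresponding disk, and covers all of it except for points within $4\eta$ of its boundary.

First we make the reserve. Let $Z_1$ be the set of points of $I_1$ of the form $(k+\frac12)\delta$ with $k\in\Z$, let $Z_2=\omega Z_1$, and let $Z=\mu_6Z_1\subseteq\T$. Since $Z_1=1-Z_1$, the set $Z$ consists of $2/(5\delta)$ free orbits, and this number is divisible by $p$. So the disjoint disks of radius $0.49\delta$ around $Z$ can be divided into balanced tuples. Fill them, and let $a_0$ be the sum of the resulting functions.

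Next we make the absorber. Let $W$ be as in Lemma~\ref{sparse_lemma}. We have $a_0+W\leq\sum_{i=1}^n1_{D(x_i,\delta)}$, where the $x_i$ are the points used to fill the reserve, together with the points of $\delta L$ within $\delta$ of each set occurring in $W$. Here $|Z|\leq n\leq C/\delta$, after repeating points if necessary. The overlap condition of Lemma~\ref{absorber} holds with $K$ depending only on $p$, because each set occurring in $W$ has bounded diameter. So that lemma applies once $\delta$ is small in terms of $p$, and gives a set $F$.

The disks of radius $2\delta$ around the points $u\zeta^jx$, for $x\in F$, are disjoint from each other and from the reserve. They form a balanced tuple for each pair $(u,x)$. Fill these tuples, using $x$ itself when $u=1$. Then extend the family of all our disks by Lemma~\ref{packing}, and fill the new tuples. Let $a_1$ be the sum of the functions in this paragraph. Then
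\[a_1\geq\sum_{x\in F}1_{D(x,\delta)},\qquad\partial(a_0+a_1)=1-1_X\]
for a set $X\subseteq\T$ whose $4\eta$-neighborhood has area at most $\epsilon+C\eta\epsilon^{-70}\leq2\epsilon$.

Now we cover $X$ by edges whose other vertices are in the reserve. Using the grid squares which meet a fundamental parallelogram of $L$, partition $X$ into the projections of sets $X_1,\ldots,X_N$, where $N\leq C\epsilon/\eta^2$ and $X_i$ lies in a grid square with center $y_i$. Each $X_i$ is a union of cells of an arrangement of at most $C\eta^{-2}$ lines parallel to vectors in $\Theta$. So up to a null set it is a union of at most $C\eta^{-4}$ nonoverlapping $\theta$-polygons.

Let $Z_1'$ and $Z'_2$ be the open $0.4\delta$-neighborhoods of $Z_1$ and $Z_2$ in $\T$. The sums of two points of $Z_1$ and $p-3$ points of $Z_2$ fill a coset of $\delta L/L$. So every point of $\T$ is a sum of two points of $Z'_1$ and $p-3$ points of $Z_2'$. By compactness, a uniformly random $z\in\Sigma$ with any prescribed $z_0$ has $z_1,\ldots,z_q\in Z'_1\cup Z'_2$ with probability at least $1/C_\delta$.

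We choose $y_i'\in y_i+L$ successively so that the points $\zeta^jy_i'$ for $1\leq j\leq q$ lie in $Z'_1\cup Z'_2$, and the difference of any two of these $qN$ points is more than $4\eta$ from $E$ in $\T$. For a random $z\in\Sigma$ with $z_0=y_i$, each new difference is uniformly distributed. So the second condition fails with probability at most $CNB^q\eta^2\leq C\epsilon^{1/p}$, which is less than $1/C_\delta$. Hence Lemma~\ref{dense} provides $y_i'$.

Let $a_2=\sum_i1_{X_i+y'_i-y_i}$. The sets $\zeta^j(X_i+y'_i-y_i)$ for $j\geq1$ project to disjoint subsets of the region covered by $a_0$. Let $U$ be their union, lifted to the $\delta$-neighborhood of $I$. Then
\[\partial(a_0+a_1+a_2)=1+\per1_U,\qquad\per1_U\leq\partial a_0.\]
The set $U$ has area at most $2q\epsilon$, and it is a union of at most $C\eta^{-6}\leq\epsilon^{-500}$ nonoverlapping $\theta$-polygons. Points from two different sets do not differ by an element of $E$, by our choice of the $y'_i$. Points from the same set differ by at most $2\eta<\delta B^{-q}/2$. So $U$ is sparse.

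By Lemma~\ref{sparse_lemma}, there is an integer-valued $b$ with $|b|\leq W$ and $\partial b=\per1_U$. Apply Lemma~\ref{absorber}(2) to $a=a_0-b$ to obtain $a'$. Then $a'+a_1+a_2$ is a nonnegative integer-valued Riemann function, and
\[\partial(a'+a_1+a_2)=\partial(a_0+a_1+a_2)-\partial b=1.\]
The theorem follows from Lemma~\ref{reduction}.
\end{proof}

Our use of Lemma~\ref{dense} places the parts of the tile far from each other, and our balanced tuples are adapted to the single relation among the $p$th roots of unity. We do not know how to remove either restriction.

\begin{problem}
Can the tile in Theorem~\ref{main_thm} be connected? Is there, for every $n$, a planar lattice with a fundamental domain invariant under rotation by $2\pi/n$?
\end{problem}

\appendix

\section{Proof of Lemma~\ref{toast}}\label{toast_appendix}

We follow the construction in the appendix of \cite{MU}. Since we only need to cover almost every orbit, each stage can be kept Jordan measurable.

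Cover the torus by finitely many disks, so small that no two points of one disk are within $R_n$ in the orbit metric. Go through the disks in order, and add to $V_n$ those points which are more than $R_n$ from all points added earlier. Then $V_n$ is Jordan measurable, its points are more than $R_n$ apart, and every point is within $R_n$ of it.

We define the pieces by induction on $n$. Given $v\in V_n$, start with the $R_n/5$-ball around $v$. For $i=n-1,\ldots,1$ in turn, find the pieces of level $i$ which are within $R_i/10$ of the current set, and add their $R_i/10$-neighborhoods to it. Let $S_n(v)$ be the result. Step $i$ adds only points within $R_i$ of the current set, and $\sum_{i<n}R_i<R_n/99$. So $S_n(v)$ lies in the $R_n/4$-ball around $v$, and distinct pieces of level $n$ are more than $R_n/2$ apart. The shape of $S_n(v)$ depends on whether $v$ lies in finitely many translates of $V_1,\ldots,V_{n-1}$, which gives (1).

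A piece of level $i<n$ which is not used at step $i$ is more than $R_i/10$ from the set obtained at that step. Later steps reduce this distance by less than $R_i/99$, so it stays above $100$. This gives (2).

Finally, $V_n$ has normalized measure at least $(2R_n+1)^{-d}$, so the measure of the union of the $R_n/10$-balls around its points is bounded below independently of $n$. Hence a set of points of positive measure lies in such balls for infinitely many $n$. Every finite subset of the orbit of such a point is contained in a piece, and (3) follows by ergodicity. \qed

\end{document}
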